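\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cla}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\boo}{\mathbf 0}
\newcommand{\be}{\mathbf e}
\newcommand{\prob}{\mathbb P}
\newcommand{\event}{\mathcal E}
\numberwithin{equation}{section}

\begin{document}
\title{Anderson-Bernoulli localization on the lattice\\ from the cone property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short, self-contained proof of the theorem of Li and Zhang that the Anderson-Bernoulli model on $\Z^3$ is localized near the bottom of the spectrum, at every disorder strength. The proof is the same on $\Z^d$ for all $d$. It uses no unique continuation principle beyond the elementary cone property, no Sperner theorem, and no free sites. The main step reveals the potential on annuli of a fixed width, and shows that in each annulus a resonance can be destroyed by changing the potential at one point of a small set known in advance.
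\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result and background}
Fix a dimension $d\geq 1$ and a disorder strength $\delta>0$. The Anderson-Bernoulli model is the operator $H=H_V:=-\Delta+\delta V$ on $\Z^d$, where
\[
\Delta u(a)=\sum_{b\sim a}\big(u(b)-u(a)\big),
\]
the sum runs over the $2d$ neighbors of $a$, and the values $V(a)$, $a\in\Z^d$, are independent and uniform on $\{0,1\}$. We write $|a|$ for the maximum norm of $a\in \Z^d$. A function $u$ is \emph{polynomially bounded} if $\sup_a(1+|a|)^{-n}|u(a)|<\infty$ for some $n$.

\begin{theorem}\label{thm:main}
There are $\lambda_*>0$ and $c_*>0$, depending only on $d$ and $\delta$, for which the following event has probability one. For all $\lambda\in[0,\lambda_*]$, every polynomially bounded $u:\Z^d\to\R$ with $Hu=\lambda u$ satisfies
\[
\sup_{a\in\Z^d}e^{c_*|a|}|u(a)|<\infty .
\]
\end{theorem}

The case $d=3$ is the main theorem of Li and Zhang \cite[Theorem 1.1]{LZ22}. The purpose of this paper is to give a simpler proof, and we keep $d$ general because it costs nothing. Dynamical localization is not discussed here.

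For potentials with a bounded density, localization was proved by the multi-scale analysis of Fr\"ohlich and Spencer \cite{FS83,FMSS85}, later simplified by von Dreifus and Klein \cite{vDK89}. Carmona, Klein and Martinelli \cite{CKM87} treated H\"older continuous laws, and the Bernoulli law when $d=1$. For the Bernoulli law with $d\ge2$, the obstacle is to show that resonances are unlikely, that is, to prove a Wegner estimate. Bourgain and Kenig \cite{BK05} did this on $\R^d$ by combining quantitative unique continuation, Sperner's lemma, and a multi-scale analysis with ``free sites''.

The proofs known on the lattice adapt that scheme. Each rests on a discrete unique continuation principle, which provides many more than $L^{d/2}$ points in a cube of side $L$ where a solution is not too small. Ding and Smart \cite{DS20} proved a probabilistic principle on $\Z^2$. Li and Zhang \cite{LZ22} proved a deterministic one on $\Z^3$, using pyramids and polynomial estimates on triangular lattices. Recently Li, Liu and Zhang \cite{LLZ26} proved a probabilistic one for all $d\geq2$, through a bootstrap argument and a propagation lemma uniform over boundary data, and obtained spectral and dynamical localization near the edge in all these dimensions. In these works the principle is then combined with a generalized Sperner theorem, an eigenvalue variation argument, and free sites. The resulting probability bounds are weak, so a further argument is needed to handle all energies at once, such as the two spectral reductions in \cite[Appendix C]{LZ22}.

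Our proof needs none of these steps. It gives stretched exponential probability bounds, so the passage to all energies is short as well. No result from the papers cited is used without proof.

The closest ideas are in two other works. Imbrie \cite{Imb21} used one influential site in each of a geometrically growing sequence of annuli to push eigenvalues out of an energy window. This proved localization at large disorder for potentials taking sufficiently many values. Building on this, Liu, Shi and Zhang \cite{LSZ26} treated a hierarchical Bernoulli model with high and wide barriers in every dimension, using the cone property and a martingale, again along geometric scales. We take from these papers the idea of removing resonances gradually, with one site per annulus. What we add is a way to do this on annuli of \emph{fixed} width. There are polynomially many of these, rather than logarithmically many, so a very small gain in each one is enough.

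The other ingredients are known. The cone property appears in \cite[Section 2]{LZ22}, and solving the equation layer by layer goes back at least to Craig and Simon \cite{CS83}. The induction on scales and the final Borel-Cantelli argument are modeled on \cite{vDK89}. The use of rational dependence on the energy, to pass from one energy to all, is in the spirit of Chulaevsky \cite{Chu12}. The base case is a standard random walk estimate.

\subsection{An outline of the proof}
Fix an energy and a scale $\ell$. Call a point good if every solution is smaller there, by a factor $\gamma<\frac12$, than its maximum within distance $\ell$. Assuming that bad points are rare, we must show that the origin is very likely to be good at a scale $L$ which is a large power of $\ell$.

Cut the cube of radius $L$ into concentric shells of width $\ell$, and follow the maximum of a solution from shell to shell. Along a run of good shells, once this maximum starts to rise it keeps rising at the desired rate. By the cone property it never drops by more than a factor $e^{C\ell}$ in one step. So we only need to exclude solutions that keep falling along a long run of good shells.

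A solution that is \emph{pinned}, meaning that it vanishes, at all the bad points always rises, by the maximum principle. We remove the pins one at a time. The key estimate (Theorem \ref{thm:unpin}) says that removing one pin $z$ is very unlikely to allow a solution that falls for a long time.

To prove it, consider the potentials $V$ that do allow such a solution $u_V$, and normalize $u_V(z)=1$. Reveal the potential in a cube. Let $M$ be the largest value that any $|u_V|$ consistent with this information takes in the next shell, and let $a_0$ be a point where it is attained. We never need to know how small $M$ is. The difference of two such solutions is pinned at $z$, so it rises inside the revealed cube. This lets us compare the solutions near $a_0$, and shows that each of them is at least $e^{-C\ell}M$ at some point $b$ within distance $\ell^3$ of $a_0$. By Green's identity, changing $V(b)$ destroys the resonance, and this is already decided by the potential on an annulus of width $3\ell^3$. There are only $O(\ell^{3d})$ candidates for $b$, however large the revealed cube is. Hence each annulus destroys the resonance with conditional probability at least of order $\ell^{-3d}$, and we can afford as large a power of $\ell$ as we like for the number of annuli.

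\subsection*{Organization of remaining text}
Section \ref{sec:cone} contains two elementary lemmas. In Section \ref{sec:fra} we state the key estimate and use it to run the induction on scales at a fixed energy. The key estimate is proved in Section \ref{sec:unpin}. Appendix \ref{app:base} gives the base case of the induction, and Appendix \ref{app:loc} completes the proof of Theorem \ref{thm:main}.

\section{Cone properties}\label{sec:cone}
From now on the energy $\lambda$ lies in $[0,1]$. In this section $V:\Z^d\to\{0,1\}$ is arbitrary. For a finite set $S$ we write $\|u\|_S:=\max_{a\in S}|u(a)|$.

\begin{defn}
Let $Q_r(a):=\{b\in\Z^d:|b-a|\leq r\}$ and $Q_r:=Q_r(\boo)$. For an integer $r\ge1$, a function $u:\Z^d\to\R$ is a \emph{solution on $Q_r(a)$} if $Hu=\lambda u$ at every point of $Q_{r-1}(a)$. This involves only the values of $u$ on $Q_r(a)$, and of $V$ on $Q_{r-1}(a)$.

Given an integer scale $\ell\geq 2$, let $B_j:=Q_{j\ell}$. The \emph{shells} are $A_0:=\{\boo\}$ and $A_j:=B_j\setminus B_{j-1}$ for $j\geq1$. We put
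\[
N_j(u):=\|u\|_{A_j},\qquad K:=4d+\delta,\qquad \Gamma:=K^{2\ell}.
\]
\end{defn}

The equation $(H-\lambda)u(b)=h(b)$ can be solved for the value at any one neighbor $c$ of $b$:
\begin{equation}\label{eq:solve}
u(c)=(2d+\delta V(b)-\lambda)\,u(b)-\sum_{c'\sim b,\ c'\neq c}u(c')-h(b).
\end{equation}
The absolute values of the coefficients on the right add up to at most $K$. Both lemmas below come from this.

\begin{lemma}[Cone property]\label{lem:cone}
If $j\geq0$ and $u$ is a solution on $B_{j+1}$, then $N_j(u)\leq\Gamma N_{j+1}(u)$.
\end{lemma}
\begin{proof}
Let $a\in B_j$, and choose $v\in\{\pm\be_1,\dots,\pm\be_d\}$ with $a\cdot v=|a|$. The point $b=a+v$, and all its neighbors other than $a$, have norm $|a|+1$ or $|a|+2$. Since $\ell\geq2$, the equation holds at $b$. By \eqref{eq:solve}, one of these points $a'$ has $|u(a)|\leq K|u(a')|$. Starting in $A_j$ and repeating, we enter $A_{j+1}$ after at most $\ell$ steps.
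\end{proof}

\begin{lemma}\label{lem:solve}
Let $r\geq1$ be an integer and $h:Q_{r-1}(a)\to\R$. There is a function $w$ with $(H-\lambda)w=h$ on $Q_{r-1}(a)$ and $\|w\|_{Q_r(a)}\leq K^{2r-1}\|h\|_{Q_{r-1}(a)}$.
\end{lemma}
\begin{proof}
Set $w=0$ outside $Q_{r-1}(a)+\be_1$. Go through the points $b\in Q_{r-1}(a)$ in order of increasing first coordinate, and define $w(b+\be_1)$ by \eqref{eq:solve} with $c=b+\be_1$. The right side only involves points whose first coordinate is at most that of $b$, where $w$ is already defined. There are $2r-1$ layers, and each multiplies the bound by at most $K$.
\end{proof}

\section{General framework}\label{sec:fra}
In this section the energy is fixed. We work with solutions directly, rather than with resolvents.

\begin{defn}
A point $a$ is \emph{$(\ell,m)$-good} if every solution $u$ on $Q_\ell(a)$ satisfies
\[
|u(a)|\leq e^{-m\ell}\|u\|_{Q_\ell(a)} .
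\]
Otherwise it is \emph{$(\ell,m)$-bad}. For a given $\lambda$, this depends only on $V$ in $Q_{\ell-1}(a)$.
\end{defn}

Set $\alpha:=6d+16$ and $\kappa:=\frac1{2\alpha}$. The goal of this section is the following estimate, from which Theorem \ref{thm:main} is deduced in Appendix \ref{app:loc}.

\begin{theorem}\label{thm:fixed}
There are $\lambda_*,\mu\in(0,1)$ and an integer $\ell_0\geq2$, depending only on $d$ and $\delta$, such that the scales $\ell_{n+1}:=\ell_n^\alpha$ satisfy
\[
\prob\big[\boo\text{ is $(\ell_n,\mu)$-bad}\big]\leq\exp(-\ell_n^\kappa)
\]
for all $n\geq0$ and $\lambda\in[0,\lambda_*]$.
\end{theorem}

Below we fix a scale $\ell$ and a rate $m\in[\ell^{-1},1]$, and write $\gamma:=e^{-m\ell}<\frac12$. ``Good'' means $(\ell,m)$-good, and a shell is good if all its points are. ``Large $\ell$'' means larger than a constant depending only on $d$ and $\delta$.

We first record two consequences of goodness. One is that it tolerates an error in the equation.

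\begin{lemma}\label{lem:source}
Let $u:\Z^d\to\R$ be any function. If $a$ is good, then
\begin{equation}\label{eq:source1}
|u(a)|\leq\gamma\|u\|_{Q_\ell(a)}+\Gamma\|(H-\lambda)u\|_{Q_{\ell-1}(a)} .
\end{equation}
If $s\geq1$ is an integer and all points of $Q_{s\ell}(a)$ are good, then
\begin{equation}\label{eq:source2}
|u(a)|\leq\gamma^s\|u\|_{Q_{s\ell}(a)}+2\Gamma\|(H-\lambda)u\|_{Q_{s\ell}(a)} .
\end{equation}
\end{lemma}
\begin{proof}
Take $w$ from Lemma \ref{lem:solve} with $r=\ell$ and $h=(H-\lambda)u$. Then $u-w$ is a solution on $Q_\ell(a)$, so $|u(a)|\leq\gamma\|u\|_{Q_\ell(a)}+2\|w\|_{Q_\ell(a)}$. This gives \eqref{eq:source1}, as $2K^{2\ell-1}\leq\Gamma$. Iterating $s$ times and using $\sum_{t\ge0}\gamma^t\leq2$ gives \eqref{eq:source2}.
\end{proof}

The other describes how a solution can behave along good shells.

\begin{defn}
A function $u$ \emph{rises at $j$} if $N_j(u)\leq\gamma N_{j+1}(u)$. A finite set $Z\subset\Z^d$ \emph{controls $A_j$} if every solution on $B_{j+1}$ that vanishes on $Z$ rises at $j$.
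\end{defn}

\begin{lemma}\label{lem:shell}
Let $1\leq i\leq j$. Suppose that $A_i,\dots,A_j$ are good and that $u$ is a solution on $B_{j+1}$.
\begin{enumerate}
\item[(a)] If $u$ rises at $i$, then it rises at every $t\in[i,j]$.
\item[(b)] If $u$ does not rise at $j$, then $0<N_t(u)\leq\gamma N_{t-1}(u)$ for every $t\in[i,j]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t\in[i,j]$ and write $N_t=N_t(u)$. For $a\in A_t$ we have $Q_\ell(a)\subset A_{t-1}\cup A_t\cup A_{t+1}$, so $N_t\leq\gamma\max\{N_{t-1},N_t,N_{t+1}\}$. As $\gamma<1$, this gives $N_t\leq\gamma\max\{N_{t-1},N_{t+1}\}$. If $u$ does not rise at $t$, it follows that $0<N_t\leq\gamma N_{t-1}$, and so $u$ does not rise at $t-1$ either. Both statements follow by downward induction on $t$.
\end{proof}

We can now state the key estimate, which takes the place of the Wegner estimate. Put
\[
L:=\ell^\alpha,\qquad R:=L/\ell,\qquad J:=\ell^{4d+8},
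\]
so that $Q_L=B_R$.

\begin{theorem}[Removing one pin]\label{thm:unpin}
Let $\ell$ be large, $m\in[\ell^{-1},1]$ and $\lambda\in[0,1]$. Fix a finite set $Z\subset\Z^d$, a point $z\in\Z^d$, and an integer $1\leq j<R-J$. Let $\event(Z,z,j)$ be the event that
\begin{enumerate}
\item the shells $A_j,\dots,A_{j+J}$ are good,
\item $Z\cup\{z\}$ controls $A_j$,
\item $Z$ does not control $A_{j+J}$.
\end{enumerate}
Then $\prob[\event(Z,z,j)]\leq\exp(-\ell^{d+4})$.
\end{theorem}

We postpone the proof to Section \ref{sec:unpin}, and first use the theorem to pass from scale $\ell$ to scale $L$.

\begin{prop}[Multi-scale step]\label{prop:step}
Let $\ell$ be large, $m\in[\ell^{-1},1]$ and $\lambda\in[0,1]$. If $\boo$ is $(\ell,m)$-bad with probability at most $\exp(-\ell^\kappa)$, then $\boo$ is $(L,m-\ell^{-2})$-bad with probability at most $\exp(-L^\kappa)$.
\end{prop}
\begin{proof}
Let $D$ be the set of $(\ell,m)$-bad points of $Q_L$, and let $k:=\ell^{d+2}$. We discard two events.

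The first is $|D|>k$. Since $k\geq\ell(2\ell)^d$, on this event some coset of $2\ell\Z^d$ contains $\ell$ points of $D$. Distinct points of one coset are bad independently. So the probability is at most $(|Q_L|\exp(-\ell^\kappa))^\ell\leq e^{-\ell}$.

The second is the union of the events $\event(Z,z,j)$ over all $Z\subset Q_L$ with $|Z|<k$, all $z\in Q_L$, and all $1\leq j<R-J$. There are at most $(|Q_L|+1)^kR\leq\exp(\ell^{d+3})$ such triples. By Theorem \ref{thm:unpin}, this union also has probability at most $e^{-\ell}$.

We have $2e^{-\ell}\leq\exp(-\sqrt\ell)=\exp(-L^\kappa)$. It remains to show that $\boo$ is $(L,m-\ell^{-2})$-good when neither event occurs. Call $j\in\{0,\dots,R-1\}$ \emph{clear} if $j>kJ$ and the shells $A_{j-kJ},\dots,A_j$ are good.

\begin{cla}\label{cla:clear}
If $j$ is clear, then the empty set controls $A_j$.
\end{cla}
\begin{proof}
Let $i:=j-|D|J\geq1$, and let $u$ be a solution on $B_{i+1}$ that vanishes on $D$. Each point of $B_i$ is good or is a zero of $u$, so $\|u\|_{B_i}\leq\gamma\|u\|_{B_{i+1}}$. As $\gamma<1$, this gives $\|u\|_{B_i}\leq\gamma N_{i+1}(u)$. Thus $D$ controls $A_i$.

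Now delete the points of $D$ one at a time. The shells $A_i,\dots,A_j$ are good, and none of the events $\event(Z,z,\cdot)$ above occurs. Hence, by induction on $t$, the set left after $t$ deletions controls $A_{i+tJ}$. Take $t=|D|$.
\end{proof}

Each point of $D$ prevents at most $kJ+1$ indices from being clear. So at most $(k+1)(kJ+1)\leq4\ell^{6d+12}$ indices are not clear. Let $u$ be a solution on $Q_L$. We apply Claim \ref{cla:clear} at the clear indices and Lemma \ref{lem:cone} at the others, and get
\[
|u(\boo)|=N_0(u)\leq\gamma^R\,(\Gamma/\gamma)^{4\ell^{6d+12}}N_R(u)\leq\exp\big(-mL+\ell^{6d+14}\big)\|u\|_{Q_L}.
\]
Here we used $\log(\Gamma/\gamma)\leq(2\log K+1)\ell$ and that $\ell$ is large. Since $\ell^{6d+14}=\ell^{-2}L$, this is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Take $\ell_0$ large, and set $\lambda_*:=e^{-3}K^{-2\ell_0}$ and $\mu:=\ell_0^{-1}$. Let $m_0:=2\ell_0^{-1}$ and $m_{n+1}:=m_n-\ell_n^{-2}$. Since $\sum_n\ell_n^{-2}\leq\ell_0^{-1}$, we have $1\geq m_n\geq\mu\geq\ell_n^{-1}$ for all $n$. Let $\lambda\in[0,\lambda_*]$. By Proposition \ref{prop:base} for $n=0$, and then by Proposition \ref{prop:step}, the origin is $(\ell_n,m_n)$-bad with probability at most $\exp(-\ell_n^\kappa)$. An $(\ell_n,m_n)$-good point is $(\ell_n,\mu)$-good, so the theorem follows.
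\end{proof}

\section{Revealing the potential: proof of the key estimate}\label{sec:unpin}

\begin{proof}[Proof of Theorem \ref{thm:unpin}]
Let $s:=\ell^2$ and $\varepsilon:=2^{-s}$. Since $\Gamma$ is only exponential in $\ell$ and $|Q_L|$ is polynomial in $\ell$, for large $\ell$ we have
\begin{equation}\label{eq:large}
\Gamma\geq2+2\delta,\qquad\varepsilon\leq\Gamma^{-6},\qquad4d\,|Q_L|\,\varepsilon^2<\delta\,\Gamma^{-9}.
\end{equation}

The event $\event:=\event(Z,z,j)$ depends only on the potential in $B_{j+J+1}$, so we regard it as a subset of the finite set $\{0,1\}^{B_{j+J+1}}$. For each $V\in\event$, use Condition 3 to fix a solution $u_V$ on $B_{j+J+1}$, for the potential $V$, that vanishes on $Z$ and does not rise at $j+J$. By Lemma \ref{lem:shell}(a) it does not rise at $j$, so Condition 2 forces $u_V(z)\neq0$. After rescaling, and by Lemma \ref{lem:shell}(b),
\begin{equation}\label{eq:uV}
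u_V|_Z=0,\qquad u_V(z)=1,\qquad 0<N_t(u_V)\leq\tfrac12N_{t-1}(u_V)\quad\text{for } j\leq t\leq j+J.
\end{equation}

We will reveal the potential $3s$ shells at a time. To study one step, fix an integer $i$ with
\begin{equation}\label{eq:range}
j+s\leq i\leq j+J-3s-1 ,
\end{equation}
and fix $\sigma\in\{0,1\}^{B_i}$ such that $\event_\sigma:=\{V\in\event:V|_{B_i}=\sigma\}$ is not empty. Define
\[
M:=\max_{V\in\event_\sigma}N_{i+1}(u_V)>0 .
\]
By \eqref{eq:uV},
\begin{equation}\label{eq:fall}
N_t(u_V)\leq2^{-(t-i-1)}M\qquad\text{for }V\in\event_\sigma\text{ and }i+1\leq t\leq j+J.
\end{equation}
Our first claim compares two of these solutions. If one is not small at $a$, then the other is not small either at $a$ or at a nearby point where the potentials differ.

\begin{cla}\label{cla:compare}
Let $V,W\in\event_\sigma$ and $a\in B_{i+s+1}\setminus B_i$, and put $S:=\{a\}\cup\{b\in Q_{s\ell}(a):V(b)\neq W(b)\}$. Then
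\[
|u_V(a)|\leq\Gamma^2\big(\|u_W\|_S+\varepsilon M\big).
\]
\end{cla}
\begin{proof}
The function $f:=u_V-u_W$ vanishes on $Z\cup\{z\}$, and
\begin{equation}\label{eq:f}
(H_V-\lambda)f=\delta\,(W-V)\,u_W\qquad\text{on }B_{j+J}.
\end{equation}
In particular $f$ is a solution on $B_i$ for the potential $V$. It rises at $j$ by Condition 2, and hence at every $t\in[j,i-1]$ by Lemma \ref{lem:shell}(a). So for $j\leq t\leq i$,
\[
N_t(f)\leq N_i(f)\leq N_i(u_V)+N_i(u_W)\leq2\Gamma M,
\]
where the last step is Lemma \ref{lem:cone} applied to $u_V$ and to $u_W$. For $i<t\leq j+J$ we have $N_t(f)\leq2M$ by \eqref{eq:fall}. Thus $|f|\leq2\Gamma M$ on $A_j\cup\dots\cup A_{j+J}$.

The cube $Q_{s\ell}(a)$ lies in $A_{i+1-s}\cup\dots\cup A_{i+2s+1}$. By \eqref{eq:range} these shells are among $A_j,\dots,A_{j+J}$, so they are good for $V$. Now \eqref{eq:source2} and \eqref{eq:f} give
\[
|f(a)|\leq2\Gamma\varepsilon M+2\delta\Gamma\|u_W\|_S .
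\]
Finally $|u_V(a)|\leq|f(a)|+\|u_W\|_S$, and both $2\Gamma$ and $1+2\delta\Gamma$ are at most $\Gamma^2$ by \eqref{eq:large}.
\end{proof}

Call an extension of $\sigma$ to $B_{i+3s}$ \emph{admissible} if it is the restriction of some element of $\event_\sigma$. Choose $V_0\in\event_\sigma$ and $a_0\in A_{i+1}$ with $|u_{V_0}(a_0)|=M$, and let
\[
T:=Q_{s\ell}(a_0)\setminus B_i\ \subset\ B_{i+s+1}\setminus B_i .
\]
The set $T$ is chosen once for the given $\sigma$, and does not depend on the extension.

\begin{cla}\label{cla:flip}
Every admissible extension can be made inadmissible by changing its value at one point of $T$.
\end{cla}
\begin{proof}
Let the extension be the restriction of $W\in\event_\sigma$. Apply Claim \ref{cla:compare} to $V_0$, $W$ and $a_0$. The two potentials agree on $B_i$, so $S\subset T$. Hence there is $b\in T$ with
\[
|u_W(b)|\geq(\Gamma^{-2}-\varepsilon)M\geq\Gamma^{-3}M .
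\]
Suppose that changing the value at $b$ gives another admissible extension. Then there is $W'\in\event_\sigma$ which, within $B_{i+3s}$, differs from $W$ exactly at $b$. Apply Claim \ref{cla:compare} to $W$, $W'$ and $b$. This time $S=\{b\}$, because $Q_{s\ell}(b)\subset B_{i+3s}$. Therefore
\[
|u_{W'}(b)|\geq(\Gamma^{-5}-\varepsilon)M\geq\Gamma^{-6}M .
\]
On $B_{i+3s}$ we have $u_{W'}\Delta u_W-u_W\Delta u_{W'}=\delta\,(W-W')\,u_Wu_{W'}$. Sum this over $B_{i+3s}$. On the left the interior edges cancel, and on the right only $b$ contributes, so
\[
\sum_{\substack{c\in B_{i+3s},\ c'\notin B_{i+3s}\\ c\sim c'}}\big(u_{W'}(c)\,u_W(c')-u_W(c)\,u_{W'}(c')\big)=\pm\,\delta\,u_W(b)\,u_{W'}(b).
\]
The sum has at most $2d|Q_L|$ terms. In each of them $c\in A_{i+3s}$ and $c'\in A_{i+3s+1}$, so all four factors are at most $\varepsilon M$ in absolute value, by \eqref{eq:range} and \eqref{eq:fall}. We obtain $\delta\,\Gamma^{-9}M^2\leq4d|Q_L|\varepsilon^2M^2$, which contradicts \eqref{eq:large}.
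\end{proof}

Claim \ref{cla:flip} gives a map from the admissible extensions to the inadmissible ones, under which each extension has at most $|T|$ preimages. Since $|T|+1\leq(2\ell^3+1)^d+1\leq\ell^{3d+1}$, the proportion of extensions of $\sigma$ that are admissible is at most
\begin{equation}\label{eq:gain}
\frac{|T|}{|T|+1}\leq1-\ell^{-3d-1}.
\end{equation}

It remains to repeat this step. Let $n:=\ell^{4d+5}$, and $i_t:=j+s+3st$ for $0\le t\le n$. As $s+3sn+1\leq J$, the indices $i_0,\dots,i_{n-1}$ satisfy \eqref{eq:range}. Let $p_t$ be the probability that the random potential agrees on $B_{i_t}$ with some element of $\event$. Given the potential on $B_{i_t}$, its extension to $B_{i_{t+1}}$ is uniformly distributed. So \eqref{eq:gain} gives $p_{t+1}\leq(1-\ell^{-3d-1})p_t$, and
\[
\prob[\event]\leq p_n\leq\exp(-n\ell^{-3d-1})=\exp(-\ell^{d+4}).\qedhere
\]
\end{proof}

\appendix

\section{The base case}\label{app:base}
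This is the only place where the energy has to be close to $0$.

\begin{prop}\label{prop:base}
If $\ell$ is large and $0\leq\lambda\leq e^{-3}K^{-2\ell}$, then $\boo$ is $(\ell,2\ell^{-1})$-bad with probability at most $\exp(-\ell^\kappa)$.
\end{prop}
\begin{proof}
We begin with energy $0$. Let $(X_t)$ be a simple random walk from $\boo$, independent of $V$, and let $\tau$ be the first time that $|X_t|=\ell$. Put
\[
F(V):=\mathbf E\prod_{t<\tau}\Big(1+\frac{\delta V(X_t)}{2d}\Big)^{-1},
\]
where $\mathbf E$ averages over the walk only. The equation $Hu(a)=0$ says that $u(a)$ is $(1+\delta V(a)/(2d))^{-1}$ times the mean of $u$ over the neighbors of $a$. By optional stopping, every solution on $Q_\ell$ at energy $0$ satisfies $|u(\boo)|\leq F(V)\|u\|_{Q_\ell}$.

Before time $\tau$ the walk visits at least $\ell$ distinct points. Averaging over $V$ first, we get $\mathbb E F(V)\leq\theta^\ell$, where $\theta:=\frac12+\frac12(1+\frac{\delta}{2d})^{-1}<1$. By Markov's inequality, outside an event of probability at most $e^3\theta^\ell\leq\exp(-\ell^\kappa)$ we have $F(V)\leq e^{-3}$, and then $\boo$ is $(\ell,3\ell^{-1})$-good at energy $0$.

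In that case, let $u$ be a solution on $Q_\ell$ at energy $\lambda$. Applying \eqref{eq:source1} at energy $0$ gives
\[
|u(\boo)|\leq\big(e^{-3}+K^{2\ell}\lambda\big)\|u\|_{Q_\ell}\leq e^{-2}\|u\|_{Q_\ell}.\qedhere
\]
\end{proof}

\section{Deducing Anderson localization from the fixed energy estimate}\label{app:loc}
Let $\lambda_*$, $\mu$ and $\ell_n$ be as in Theorem \ref{thm:fixed}. We first show that two distant points are unlikely to be bad at a common energy.

\begin{lemma}\label{lem:two}
Let $n$ be large, $L=\ell_n$, and $|a-b|\geq2L$. With probability at least $1-6|Q_L|\exp(-L^\kappa)$, there is no $\lambda\in[0,\lambda_*]$ at which both $a$ and $b$ are $(L,\mu/2)$-bad.
\end{lemma}
\begin{proof}
Let $\Phi=\Phi(\lambda)$ be the matrix of the map $u\mapsto(H-\lambda)u$ from $\R^{Q_L(a)}$ to $\R^{Q_{L-1}(a)}$. It is surjective for $\lambda\in[0,1]$ by Lemma \ref{lem:solve}, so the orthogonal projection onto its kernel is $I-\Phi^{\top}(\Phi\Phi^{\top})^{-1}\Phi$. The $(a,a)$ entry of this projection equals
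\[
\rho_a(\lambda):=\max\Big\{u(a)^2:\ u\text{ is a solution on }Q_L(a),\ \sum_{c\in Q_L(a)}u(c)^2\leq1\Big\}.
\]
Define $\Sigma_a:=\{\lambda\in[0,\lambda_*]:\rho_a(\lambda)\geq2e^{-2\mu L}\}$, and $\Sigma_b$ likewise. This random set has three properties.
\begin{enumerate}
\item If $a$ is $(L,\mu)$-good at $\lambda$, then $\rho_a(\lambda)\leq e^{-2\mu L}$. By Theorem \ref{thm:fixed} and translation invariance, $\prob[\lambda\in\Sigma_a]\leq\exp(-L^\kappa)$ for each fixed $\lambda$.
\item If $\lambda\in[0,\lambda_*]\setminus\Sigma_a$, then $a$ is $(L,\mu/2)$-good at $\lambda$, because $(2|Q_L|)^{1/2}e^{-\mu L}\leq e^{-\mu L/2}$ for large $n$.
\item On $[0,\lambda_*]$ we have $\det(\Phi\Phi^\top)>0$, and by Cramer's rule $(\rho_a-2e^{-2\mu L})\det(\Phi\Phi^{\top})$ is a polynomial in $\lambda$ of degree at most $2|Q_L|$. So $\Sigma_a$ is a union of at most $3|Q_L|$ disjoint closed intervals, some of which may be points.
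\end{enumerate}
By the second property, it suffices to bound the probability that $\Sigma_a$ and $\Sigma_b$ intersect. If two closed intervals intersect, then one of them contains the left endpoint of the other. So in that case one of the at most $3|Q_L|$ left endpoints of $\Sigma_a$ lies in $\Sigma_b$, or the same holds with $a$ and $b$ exchanged. The two sets are determined by the potential on the disjoint cubes $Q_{L-1}(a)$ and $Q_{L-1}(b)$. Conditioning on one cube and applying the first property to the other, we see that each alternative has probability at most $3|Q_L|\exp(-L^\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The number of pairs of points in $Q_{7\ell_{n+1}}$ is polynomial in $\ell_n$. By Lemma \ref{lem:two} and the Borel-Cantelli lemma, almost surely the following is true for all large $n$: whenever $a,b\in Q_{7\ell_{n+1}}$, $|a-b|\geq2\ell_n$ and $\lambda\in[0,\lambda_*]$, at least one of $a$ and $b$ is $(\ell_n,\mu/2)$-good at $\lambda$. Fix a potential with this property.

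Let $\lambda\in[0,\lambda_*]$, and let $u$ be polynomially bounded with $Hu=\lambda u$. We may assume that $u(a)\neq0$ for some $a$. Since $e^{-\mu\ell_n/2}\|u\|_{Q_{\ell_n}(a)}\to0$, the point $a$ is $(\ell_n,\mu/2)$-bad for all large $n$. Hence, for all large $n$, every point whose distance from $a$ lies in $[2\ell_n,6\ell_{n+1}]$ is $(\ell_n,\mu/2)$-good.

Take any $b$ with $r:=|b-a|$ large. Choose $n$ with $4\ell_n\leq r<4\ell_{n+1}$, and let $s:=\lfloor r/(2\ell_n)\rfloor$, so that $r/4\leq s\ell_n\leq r/2$. All points of $Q_{s\ell_n}(b)$ are then $(\ell_n,\mu/2)$-good, and \eqref{eq:source2} gives
\[
|u(b)|\leq e^{-\mu r/8}\,\|u\|_{Q_{2r}(a)} .
\]
The last factor grows at most polynomially in $r$, so the theorem holds with $c_*=\mu/10$.
\end{proof}

\end{document}
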